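# Subconvexity for GL(3) at prime Steinberg level, and mass equidistribution with a power saving

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a level-aspect subconvex bound for every cuspidal representation of $\mathrm{GL}_3/\mathbb Q$ that is Steinberg at a large prime. Over $\mathbb Q$, this proves the hypothesis in Nelson's conditional subconvexity theorem for $L(\frac12,\operatorname{ad}\pi\times\tau)$. It also gives mass equidistribution with a power saving for holomorphic and Maass newforms of prime level.

## 1. Introduction

All cuspidal representations are unitary and over $\mathbb Q$. We write $L(s,\cdot)$ for the finite part of an $L$-function and $C(\cdot)$ for the analytic conductor.

Let $q$ be prime. Let $\pi$ be cuspidal on $\mathrm{GL}_2$, with $\pi_q$ a twist of the Steinberg representation, and put $P_\pi=\prod_{v\ne q}C(\pi_v)$. Let $\chi$ be a unitary Hecke character and let $\tau$ be cuspidal on $\mathrm{PGL}_2$. In the $q$-aspect, the convexity bounds are
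$$L(\tfrac12,\operatorname{ad}\pi\otimes\chi)\ll q^{1/2+\varepsilon},\qquad L(\tfrac12,\operatorname{ad}\pi\times\tau)\ll q^{1+\varepsilon}.$$

### Previous results

* Nelson [N1, Theorem 2] proved a conditional result. Hypothesis (H) is a power saving in $q$ for $L(\frac12,\pi\otimes\bar\pi\otimes\chi)$, with polynomial dependence on $P_\pi C(\chi)$. It implies a power saving for $L(\frac12,\operatorname{ad}\pi\times\tau)$, with polynomial dependence on $P_\pi C(\tau)$, provided every $\tau_v$ is a principal series.
* Unconditionally, Soundararajan and Thorner [ST] save a power of the logarithm for all standard $L$-functions. Nelson [N2] proved mass equidistribution, with a logarithmic rate, for holomorphic newforms of squarefree level.
* Munshi's 2017 preprint [Mu2] states $L(\frac12,\operatorname{Sym}^2f)\ll q^{1/2-\delta}$ for holomorphic $f$ of prime level. It also announces an extension to twists and the application to equidistribution. To my knowledge it is unpublished, and the later papers [KMS, Mi] describe the $\mathrm{GL}_3$ level aspect as open. We do not use it.
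* Other power savings in the conductor on $\mathrm{GL}_3$ cover character twists (Munshi [Mu1]), uniform ramification of even depth (Hu–Nelson [HN]), and certain symmetric squares of conductor $q^3$ with ramified central character (Mitra [Mi]). None covers the Steinberg representation, whose conductor is $q^2$.

### New results

**Theorem 1.** *There are absolute constants $\delta,A>0$ with the following property. Let $\Pi$ be cuspidal on $\mathrm{GL}_3$, with $\Pi_q$ an unramified twist of the Steinberg representation. Write $C(\Pi)=q^2P$. Then*
$$L(\tfrac12,\Pi)\ll q^{1/2-\delta}P^A.$$

We do not assume self-duality or the Ramanujan conjecture, and $\Pi_v$ is arbitrary for $v\neq q$. Twisting by $|\det|^{it}$ covers the whole critical line.

**Theorem 2.** *There are absolute constants $\delta,A>0$ such that, for all $\pi,\chi$ as above,*
$$L(\tfrac12,\operatorname{ad}\pi\otimes\chi)\ll q^{1/2-\delta}(P_\pi C(\chi))^A.$$
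*Thus (H) holds over $\mathbb Q$. If every $\tau_v$ is a principal series, then unconditionally*
$$L(\tfrac12,\operatorname{ad}\pi\times\tau)\ll q^{1-\delta}(P_\pi C(\tau))^A.$$

**Corollary 3.** *Let $f$ be a holomorphic or Maass newform on $\Gamma_0(q)$, of bounded weight or eigenvalue. Let $\mu_f$ be the pushforward of its normalized $L^2$-mass to $\mathrm{SL}_2(\mathbb Z)\backslash\mathbb H$, and let $\mu$ be the hyperbolic probability measure. For an absolute $\delta>0$ and every smooth compactly supported $\Psi$,*
$$\mu_f(\Psi)=\mu(\Psi)+O_\Psi(q^{-\delta}).$$

We do not compute $\delta$ or treat other number fields. The condition on $\tau$ is inherited from [N1].

### Method

We amplify a $\mathrm{GL}_3\times\mathrm{GL}_3$ period representing $L(\frac12,\Pi)^3$. The amplification of periods follows Venkatesh [V] and Michel–Venkatesh [MV]. Blomer [Bl] used such periods for second moments, and Nelson [N3] used wave packets of minimal Eisenstein series.

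To detect the Steinberg representation, we average the wave packet over the $q+1$ vertices adjacent to an edge of the building at $q$. After $L^2$-normalization, this gives a function $F$ with $\|F\|_\infty\ll q^{1/2}$. Spectral gap bounds alone then just fail. The missing fact is that $F$ has little mass where it is nearly as large as $q^{1/2}$.

This is the main new step (Proposition 6). Its proof is modelled on Burgess's method [Bu], with Hecke neighbours replacing shifts and Gowers norms replacing Weil's bound.

Throughout, $q$ is larger than a suitable absolute constant.

## 2. Lattices, Hecke operators and edges

Let $G=\mathrm{GL}_3$ act on row vectors. Let $B\supset N$ be the upper triangular and upper unipotent subgroups, and put $K_p=G(\mathbb Z_p)$. Give
$$X=G(\mathbb Q)\mathbb R_{>0}\backslash G(\mathbb A)\cong G(\mathbb Q)\backslash\{g:|\det g|=1\}$$
its invariant probability measure. Let $L^2_0(X)$ be the orthogonal complement of the functions of $\det$.

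**Lattices.** To $g$ we attach the lattice $\{xg_\infty:x\in\mathbb Q^3,\ xg_f\in\widehat{\mathbb Z}^3\}$. This identifies functions on $X/\prod K_p$ with functions of lattices in $\mathbb R^3$ up to scaling. Let $\operatorname{sys}\Lambda$ be the minimal length of a nonzero vector after scaling $\Lambda$ to covolume one. We use three standard facts.

* A lattice with successive minima $\mu_i$ has covolume $\asymp\prod\mu_i$, and has $\asymp\prod\max(1,\rho/\mu_i)$ vectors of length at most $\rho$.
* In rank three, it has $O((\rho/\mu_1)^3)$ nonzero vectors of length at most $\rho$.
* The set $\{\operatorname{sys}<\epsilon\}$ has measure $O(\epsilon^3)$.

For unimodular $\Lambda$, put $\alpha(\Lambda)=\#\{x\in\Lambda:|x|\le2\}$. Then $1\le\alpha\ll(\operatorname{sys}\Lambda)^{-1}+(\operatorname{sys}\Lambda^*)^{-1}$, so $\alpha\in L^{5/2}(X)$.

**Hecke operators.** Let $M_{p,1}$ and $M_{p,2}$ be the averages over the $K_p$-double cosets of $\operatorname{diag}(p,1,1)$ and $\operatorname{diag}(p,1,p^{-1})$. Put $d=p^2+p+1$. On a unitary spherical representation whose Satake parameters have sum $\lambda$, their eigenvalues are
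$$\frac{p\lambda}{d},\qquad \frac{p^2|\lambda|^2-d}{d^2-d}.$$
This has three consequences.

* **(H1)** On tempered representations, $\|M_{p,j}\|\ll p^{-j}$.
* **(H2)** On $L^2_0(X)$, $\|M_{p,j}\|\ll p^{-j/2}$. Indeed, strong approximation excludes one-dimensional representations, and all others have $|\lambda|\le3p^{1/2}$ by [Ta].
* **(H3)** For at least one $j\in\{1,2\}$, the eigenvalue of $M_{p,j}$ has modulus $\gg p^{-j}$.

We call $u\in L^2(X)$ *tempered* if it generates a tempered representation of $G(\mathbb Q_p)$ for every $p$.

**Edges.** An *edge* is a pair of lattices $\Lambda_0\supset\Lambda_2$ with quotient $\mathbb F_q^2$. Equivalently, $\Lambda_2=q\Lambda_0+\mathbb Zz$ for some $z\in\mathbb P(\Lambda_0/q\Lambda_0)$. Exactly $q+1$ lattices $\Lambda_1$ lie strictly between them.

The standard Iwahori subgroup $\mathrm{Iw}$ is the stabilizer of the chain
$$\mathbb Z_q\oplus\mathbb Z_q\oplus q^{-1}\mathbb Z_q\ \supset\ \mathbb Z_q^3\ \supset\ q\mathbb Z_q\oplus\mathbb Z_q\oplus\mathbb Z_q. \tag{1}$$
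Let $K_e$ be the stabilizer of the two outer lattices, and let $T$ be the average over $K_e$. For a lattice function $u$,
$$Tu=\frac{U}{q+1},\qquad U(\Lambda_0,\Lambda_2)=\sum_{\Lambda_1}u(\Lambda_1).$$

**Lemma 4.**

(a) *If $\Psi\in L^2_0(X)$ is $K_q$-invariant, then $\|T\Psi\|_2\ll q^{-1/2}\|\Psi\|_2$.*

(b) *Let $u$ be a tempered lattice function with $|u|\le1$, and put $F=q^{1/2}Tu$. Then $\|F\|_2\ll1$. For $i\in\{0,2\}$ and $R\geq1$,*
$$\int_{\operatorname{sys}\Lambda_i<1/R}|F|^2\ll R^{-3}+q^{-1}.$$

*Proof.* Fix $\Lambda_0$. The possible $\Lambda_2$ and $\Lambda_1$ are the points and lines of a projective plane. Distinct lines meet in exactly one point, so
$$\sum_{\Lambda_2}|U|^2=q\sum_{\Lambda_1}|u|^2+\Big|\sum_{\Lambda_1}u\Big|^2.$$
Writing $\mathbb E$ for averages, we get
$$\mathbb E_{\Lambda_2}|Tu|^2\le q^{-1}\mathbb E_{\Lambda_1}|u|^2+|\mathbb E_{\Lambda_1}u|^2.$$
This computation is local at $q$, so it applies to every $K_q$-invariant function. It also applies with $\Lambda_0$ and $\Lambda_2$ interchanged. The last average is $M_{q,1}$ or its adjoint. Integrate, using (H2) for (a) and (H1) for (b). ∎

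## 3. Gowers norms on a planar Hecke orbit

Let $\mathcal Y=\mathrm{SL}_2(\mathbb Z)\backslash\mathrm{SL}_2(\mathbb R)$ be the space of planar lattices up to scaling. Let $\|\cdot\|_{C^2}$ be the supremum of the right derivatives of order at most two.

For $H:\mathbb F_q\to\mathbb C$, put $\Delta_aH(t)=H(t+a)\overline{H(t)}$. The Gowers norms are defined by
$$\|H\|_{U^k}^{2^k}=\mathbb E_{t,a_1,\dots,a_k}\Delta_{a_1}\cdots\Delta_{a_k}H(t).$$

**Lemma 5.** *For each $k\geq1$ there is $c_k>0$ with the following property. If $\vartheta$ is smooth and has mean zero on $\mathcal Y$, then $H(t)=\vartheta(q\mathbb Z^2+\mathbb Z(t,1))$ satisfies*
$$\|H\|_{U^k}\ll_k q^{-c_k}\|\vartheta\|_{C^2}.$$

*Proof.* Assume $\|\vartheta\|_{C^2}=1$. The average over sublattices of index $q$ has norm $O(q^{-1/4})$ on $L^2_0(\mathcal Y)$, and it commutes with derivatives. Sobolev's inequality at the point $\mathbb Z^2$ therefore gives the case $k=1$.

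Let $k\ge2$. For $|f|\le1$ and an integer $D\geq1$, averaging over shifts and applying Cauchy–Schwarz gives
$$\|f\|_{U^2}^4\le\max|\hat f|^2\le\mathbb E_{1\le j,j'\le D}|\mathbb E_t\Delta_{j-j'}f(t)|.$$
Apply this to $f=\Delta_{a_1}\cdots\Delta_{a_{k-2}}H$ and average over the $a_i$. Another application of Cauchy–Schwarz gives
$$\|H\|_{U^k}^{2^k}\le\mathbb E_{j,j'}\|\Delta_{j-j'}H\|_{U^{k-1}}.$$

The function $\Delta_jH$ comes from $(n_j\vartheta)\bar\vartheta$, where $n_j=\left(\begin{smallmatrix}1&0\\j&1\end{smallmatrix}\right)$. This product has $C^2$-norm $O((1+|j|)^4)$. Its mean is $O((1+|j|)^{-1/2})$, because $L^2_0(\mathcal Y)$ is tempered. Subtracting the mean and using induction, we get
$$\|H\|_{U^k}^{2^k}\ll_k D^{-1/2}+D^4q^{-c_{k-1}}.$$
Take $D\asymp q^{c_{k-1}/5}$. ∎

## 4. Large values on edges

Write $\Lambda/x$ for the orthogonal projection of $\Lambda$ to $x^\perp$. We call a lattice function $u$ *admissible* if it is tempered, $|u|\le1$, and for unimodular $\Lambda$
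$$u(\Lambda)=\sum_{x\in\Lambda\text{ primitive}}w(|x|,\Lambda/x).$$
Here $w$ is smooth, each $w(r,\cdot)$ is an $\mathrm O(2)$-invariant function of mean zero on $\mathcal Y$, and
$$\|(r\partial_r)^jw(r,\cdot)\|_{C^2}\le(1+r)^{-10}\qquad(j=0,1).$$

**Proposition 6.** *There is an absolute $\eta>0$ with the following property. Put $R=q^\eta$. Let $u$ be admissible, and let $\operatorname{sys}\Lambda_0\ge1/R$. Then only $O(q^{1/2})$ edges $(\Lambda_0,\Lambda_2)$ satisfy*
$$\operatorname{sys}\Lambda_2\ge1/R\quad\text{and}\quad|U(\Lambda_0,\Lambda_2)|>qR^{-3}.$$

For comparison, the second moment allows about $q$ such edges.

*Proof.* We will choose a large even $k$, and then $\eta$ small in terms of $k$. Exponents written $C$ or $O(1)$ are independent of $k$ and $\eta$.

Scale $\Lambda_0$ to be unimodular. Write $\Lambda_0=\mathbb Z^3g$ using a reduced basis, so that $\|g\|\ll R^2$. For $z\in\mathbb P^2(\mathbb F_q)$, put $\Lambda_z=q\mathbb Z^3+\mathbb Zz$. Let $\mathcal A$ be the set of $z$ for which $\Lambda_2=\Lambda_zg$ satisfies the two conditions. For $z\in\mathcal A$,
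$$\text{every nonzero vector of }\Lambda_z\text{ has length}\gg q^{2/3}R^{-3}. \tag{2}$$

**Step 1: splitting into short sums.** Let $z\in\mathcal A$. Consider the primitive vectors of the $q+1$ lattices $\Lambda_1$. Those in $\Lambda_2$ have length at least $q^{2/3}/R$, so they contribute $O(1)$ to $U$. The others are exactly the primitive vectors of $\Lambda_0$ outside $\Lambda_2$. Each such $x$ occurs once, with $\Lambda_1=\Lambda_2+\mathbb Zx$. Hence
$$U=\sum_{x\in\Lambda_0\text{ primitive}}w(|x|q^{-1/3},\Lambda_2/x)+O(1).$$
The terms with $|x|>Rq^{1/3}$ contribute $O(qR^{-4})$. At this cost we truncate $w$ smoothly, so that $w(r,\cdot)=0$ for $r>2R$. For $\gamma\in G(\mathbb R)$, define
$$S(\gamma,z)=\sum_{x\in\mathbb Z^3\text{ primitive}}w(|x\gamma|,\Lambda_z\gamma/x\gamma).$$

Put $L=q^{1/2}R^{-105}$, and let $\ell\in[L,2L]$ be prime. A primitive $x\in\Lambda_0$ determines the superlattice $\Lambda'=\Lambda_0+\mathbb Zx/\ell$ of index $\ell$, in which $x/\ell$ is primitive. Conversely, let $y$ be primitive in such a superlattice, with $|y|\le2Rq^{1/3}/\ell$. Then $|y|<1/R$, so $y\notin\Lambda_0$ and $\ell y$ is primitive in $\Lambda_0$. Moreover, $\Lambda_2+q\Lambda'$ and $\Lambda_2$ have the same projection along $x$.

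Write each $\Lambda'$ as $\mathbb Z^3g'$ using a reduced basis, and put
$$M=gg'^{-1},\qquad\gamma=\ell q^{-1/3}g'.$$
Then $M$ is integral, $\det M=\pm\ell$, and $\Lambda_2+q\Lambda'=\Lambda_{zM}g'$. Thus, for each $\ell$,
$$U=\sum_{\Lambda'}S(\gamma,zM)+O(qR^{-4}). \tag{3}$$

We may discard from (3) all $\Lambda'$ with $\operatorname{sys}\Lambda'<R^{-10}$. Indeed, suppose $\operatorname{sys}\Lambda'\asymp\epsilon\le R^{-10}$. A shortest vector $y$ of $\Lambda'$ lies outside $\Lambda_0$, so $\ell y\in\Lambda_0$ determines $\Lambda'$. Since $|\ell y|\ll\epsilon\ell^{2/3}$, there are $O(R^3\epsilon^3\ell^2)$ such lattices.

The vectors occurring in $S$ have length $O(R^{71})$ in the unimodular rescaling of $\Lambda'$. By successive minima, $O(R^{213}\epsilon^{-2})$ of these are primitive. The total contribution is $O(\epsilon qR^6)$, and summing over dyadic $\epsilon$ gives $O(qR^{-4})$.

For the remaining $\Lambda'$, we have
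$$\|M\|\ll q^{1/6}R^{-23},\qquad \gamma\in\Omega:=\{\gamma:\|\gamma\|\le1,\ \|\gamma^{-1}\|\le R^{81}/2\}.$$
Let $\mathcal M$ be the set of these matrices $M$, over all primes $\ell\in[L,2L]$. Distinct $\Lambda'$ give distinct $M$, and $|\mathcal M|\ll L^3\le q^{3/2}$.

**Step 2: the short sums are rarely large.** We claim that
$$\mathcal B:=\{z:\sup_{\gamma\in\Omega}|S(\gamma,z)|>R^{206}\}\quad\text{satisfies}\quad|\mathcal B|\ll_kq^2R^{C-k}. \tag{4}$$

Fix $\gamma\in\Omega$. Only $|x|\le Y:=R^{82}$ occur in $S$. Group the terms according to $(x_2,x_3)$. The group $(0,0)$ has at most two terms.

For any other group, put $n=\gcd(x_2,x_3)$. Choose a basis $f_1=e_1$, $f_2=(0,x_2,x_3)/n$, $f_3$ of $\mathbb Z^3$ with entries $O(Y)$. The group consists of vectors $x=mf_1+nf_2$ with $(m,n)=1$ and $|m|\le Y$. The map
$$af_1+bf_2+cf_3\mapsto(na-mb,c)$$
identifies $\mathbb Z^3/\mathbb Zx$ with $\mathbb Z^2$.

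All but a proportion $O(1/q)$ of the points $z$ have the form $af_1+bf_2+f_3$. For these, $\Lambda_z$ maps onto $q\mathbb Z^2+\mathbb Z(na-mb,1)$. The term indexed by $x$ is therefore $H_m(na-mb)$, where $H_m\ll1$ is as in Lemma 5. The corresponding $\vartheta$ is a translate of $w(|x\gamma|,\cdot)$ by a matrix of condition number $R^{O(1)}$. Hence
$$\|H_m\|_{U^k}\ll_kR^{O(1)}q^{-c_k}.$$

For distinct $m$, the linear forms $na-mb$ are pairwise independent modulo $q$. The generalized von Neumann inequality [TV, §11.1] bounds the average of a product of at most $k$ bounded functions of such forms by a constant times the $U^k$-norm of any one factor.

Now expand $\mathbb E_{a,b}|\sum_mH_m(na-mb)|^k$. There are $O_k(Y^{k/2})$ tuples in which no index occurs exactly once. Every other tuple contributes $O_k(R^{O(1)}q^{-c_k})$. For small enough $\eta$, the $k$-th moment of the group over all $z$ is thus $O_k(Y^{k/2})$. Summing over the $O(Y^2)$ groups gives
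$$\big(\mathbb E_z|S(\gamma,z)|^k\big)^{1/k}\ll_kY^{5/2}=R^{205}.$$
So $|S(\gamma,z)|>R^{206}/2$ for only $O_k(q^2R^{-k})$ points $z$.

Replacing $\gamma$ by $\gamma(1+\xi)\in\Omega$, with $\|\xi\|\le R^{-50}$, changes $S$ by $O(Y^3\|\xi\|)=O(R^{196})$. A union bound over a net of $R^{O(1)}$ points of $\Omega$ proves (4).

**Step 3: the points $zM$ are well spread.** Put
$$\nu(z')=\#\{(z,M)\in\mathcal A\times\mathcal M:zM=z'\}.$$
We claim that
$$\sum_{z'}\nu(z')^2\ll R^C\big(|\mathcal A|q^{3/2}+|\mathcal A|^2q\big). \tag{5}$$
The left side counts the solutions of $z_1M_1=z_2M_2$ in $\mathbb P^2(\mathbb F_q)$.

First suppose that $\mathbb Z^3M_1=\mathbb Z^3M_2$. Then $M_2M_1^{-1}$ is integral, with entries $O(q^{1/2}/L)=O(R^{105})$. So $(z_1,M_1)$ determines $(z_2,M_2)$ up to $R^{O(1)}$ choices. This gives the first term of (5).

Otherwise the two row lattices are distinct and of prime index, so their sum is $\mathbb Z^3$. The columns of the $6\times3$ matrix $\binom{M_1}{M_2}$ then form a basis of a primitive sublattice of $\mathbb Z^6$.

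Fix $z_1,z_2\in\mathcal A$, with representatives in $\mathbb F_q^3$. The columns have length at most $H:=q^{1/6}$. For some $\lambda\in\mathbb F_q^\times$, they all lie in
$$\Gamma_\lambda=\{v\in\mathbb Z^6:(z_1,-\lambda z_2)\cdot v\equiv0\bmod q\}.$$
This lattice has covolume $q=H^6$. Let $\mu_1\le\dots\le\mu_6\le q$ be its successive minima.

*Case $\mu_4>H$.* If there is a solution, its columns generate a primitive lattice of rank three containing every vector of $\Gamma_\lambda$ of length at most $H$. This lattice has covolume at least $|\det M_1|\ge L$, and all its minima are at most $H$. It therefore contains $O(H^3/L)=O(R^{105})$ vectors of length at most $H$. So each such $\lambda$ gives $R^{O(1)}$ solutions.

*Case $\mu_4\le H$.* The number of vectors of length at most $H$ is
$$\asymp\prod_i\max(1,H/\mu_i)\asymp\prod_i\max(1,\mu_i/H)\le\max(1,\mu_6/H)^2.$$
Hence there are $O(\max(1,\mu_6/H)^6)$ solutions.

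Suppose that $\mu_6\ge VH$ with $V\ge1$. By transference, the lattice $q\Gamma_\lambda^*=q\mathbb Z^6+\mathbb Z(z_1,-\lambda z_2)$ has a nonzero vector $(y_1,y_2)$ of length $O(q^{5/6}/V)$. This vector is not in $q\mathbb Z^6$. It therefore determines $\lambda$, and each $y_i$ is a nonzero vector of $\Lambda_{z_i}$. By (2), the number of such $\lambda$ is
$$\ll(R^3q^{1/6}/V)^6=R^{18}qV^{-6}.$$

Summing over dyadic $V$, the two cases give $O(qR^{O(1)})$ solutions for each pair $(z_1,z_2)$. This proves (5).

**Step 4: conclusion.** In (3), the terms with $zM\notin\mathcal B$ contribute $O(\ell^2R^{206})=O(qR^{-4})$. Every term is $O(Y^3)$. So for each $z\in\mathcal A$ and each $\ell$, there are $\gg qR^{-3}Y^{-3}$ matrices $M$ with $zM\in\mathcal B$. Summing over $z$ and $\ell$ gives
$$\sum_{z'\in\mathcal B}\nu(z')\gg|\mathcal A|q^{3/2}R^{-C}.$$
By Cauchy–Schwarz, (4) and (5),
$$|\mathcal A|^2q^3\ll_kR^{4C-k}\big(|\mathcal A|q^{7/2}+|\mathcal A|^2q^3\big).$$
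Take $k>4C$. The last term is absorbed by the left side, and $|\mathcal A|\ll q^{1/2}$. ∎

From now on $\eta$ is fixed. Let $u$ be admissible and $F=q^{1/2}Tu$. Since $|F|\le q^{1/2}$, Lemma 4(b) and Proposition 6 give
$$\int_{|F|>q^{1/2}R^{-3}}|F|^2\ll R^{-3}+q^{-1}+q\cdot\frac{q^{1/2}}{q^2}\ll R^{-3}. \tag{6}$$

## 5. The amplified period

**Proposition 7.** *There is an absolute $\delta_1>0$ with the following property. Let $N_0<q$ be a positive integer. Let $\varphi$ be a cusp form on $X$ with $T\varphi=0$ that is a spherical Hecke eigenfunction at every $p\nmid qN_0$. Let $F=q^{1/2}Tu$ with $u$ admissible. If $\Psi$ is $K_p$-invariant for all $p\nmid N_0$ and $|\Psi|\le\alpha$, then*
$$\int_X\varphi F\Psi\ll q^{-\delta_1}\Big(\int_X|\varphi|^2\alpha\Big)^{1/2}.$$

*Proof.* **Bounded $\Psi$.** Suppose first that $\Psi\ll1$. The projection of $\Psi$ onto the functions of $\det$ is bounded and $K_e$-invariant. It contributes nothing, since $T\varphi=0$. So we may assume $\Psi\in L^2_0(X)$.

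Let $g,h\in G(\mathbb A_f)$ be trivial at the primes dividing $qN_0$. We claim that
$$\langle g(F\Psi),h(F\Psi)\rangle=\langle gF,hF\rangle\langle g\Psi,h\Psi\rangle+O(R^{-3/2}). \tag{7}$$

Write $(g\Psi)\overline{h\Psi}=\Psi_1+\Psi_0$, where $\Psi_1$ is a function of $\det$ and $\Psi_0\in L^2_0(X)$. Both are bounded and $K_q$-invariant. The function $(gF)\overline{hF}$ is invariant under a compact subgroup with determinant $\widehat{\mathbb Z}^\times$. So only the mean of $\Psi_1$ contributes, and it gives the main term of (7).

The remainder is $\int(gF)\overline{hF}\,T\Psi_0$. Split this integral according to whether $|gF|\le q^{1/2}R^{-3}$. By (6) and Lemma 4, it is
$$\ll q^{1/2}R^{-3}\|F\|_2\|T\Psi_0\|_2+R^{-3/2}\|F\|_2\ll R^{-3/2}.$$
This proves (7).

Put $Q=R^{1/4}$. By (H3), there are $j\in\{1,2\}$, a set $\mathcal L$ of $\gg Q/\log Q$ primes in $[Q,2Q]$ not dividing $qN_0$, and scalars $c_\ell\ll Q^j$, such that
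$$\int\varphi F\Psi=\int\varphi\cdot\mathsf A(F\Psi),\qquad\mathsf A=\frac1{|\mathcal L|}\sum_{\ell\in\mathcal L}c_\ell M_{\ell,j}.$$
Expand $\|\mathsf A(F\Psi)\|_2^2$ and apply (7).

* For $\ell\ne\ell'$, the main term of (7) is $\langle M_{\ell,j}F,M_{\ell',j}F\rangle\langle M_{\ell,j}\Psi,M_{\ell',j}\Psi\rangle$. By (H1) and (H2), this is $O(Q^{-3j})$.
* For $\ell=\ell'$, temperedness gives $\langle gF,hF\rangle\ll\Xi(h^{-1}g)$, where $\Xi$ is Harish-Chandra's spherical function. Its average over $g,h$ in the double coset is the square of its value on that coset, which is $O(Q^{-2j})$.

Hence
$$\|\mathsf A(F\Psi)\|_2^2\ll Q^{-1}+|\mathcal L|^{-1}+Q^4R^{-3/2}\ll R^{-1/5}.$$
It follows that $\int\varphi F\Psi\ll R^{-1/10}\|\varphi\|_2$.

**General $\Psi$.** For $V\geq1$, the part $\Psi1_{\alpha\le V}$ contributes $O(VR^{-1/10}\|\varphi\|_2)$.

Put $\alpha_V=\alpha1_{\alpha>V}$. Since $\alpha\in L^{5/2}$, we have $\|\alpha_V\|_2\ll V^{-1/4}$. Lemma 4 gives
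$$\int|F|^2\alpha_V\le\|F\|_2^2\int\alpha_V+\|F\|_\infty\|F\|_2\Big\|T\Big(\alpha_V-\int\alpha_V\Big)\Big\|_2\ll V^{-1/4}.$$
By Cauchy–Schwarz, the rest of $\Psi$ contributes $O(V^{-1/8}(\int|\varphi|^2\alpha)^{1/2})$. Take $V=R^{1/20}$. ∎

## 6. Admissible wave packets

Let $a(g)\in\mathbb R_{>0}^3$ be the adelic Iwasawa coordinate, let $\rho=(1,0,-1)$, and put $\xi(s)=\Gamma_{\mathbb R}(s)\zeta(s)$. For $s\in\mathbb C^3$, define
$$E(g,s)=\prod_{i<j}\xi(1+s_i-s_j)\sum_{\gamma\in B(\mathbb Q)\backslash G(\mathbb Q)}a(\gamma g)^{s+\rho},$$
$$h(s)=e^{s_1^2+s_2^2+s_3^2}\prod_{i<j}(s_i-s_j)\big(1-(s_i-s_j)^2\big)^2.$$
The function $h^*(s)=h(s)\prod_{i<j}\xi(1+s_i-s_j)$ is entire and decays rapidly in vertical strips. It vanishes whenever $s_i-s_j=\pm1$.

Let $t\in\mathbb R^3$, and take $\sigma$ in the region where the series converges absolutely. Integrating out the variable $s_1+s_2+s_3$ gives
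$$\int_{\Re s=\sigma}h(s)e^{t\cdot s}E(g,s)\,ds=e^{-(t_1+t_2+t_3+\log|\det g|)^2/12}\,u_t(g). \tag{8}$$
Here, for a constant $c$,
$$u_t(g)=\sum_\gamma f_t(a(\gamma g)),\qquad f_t(a)=c\int_{\substack{s_1+s_2+s_3=0\\ \Re s=0}}h^*(s)e^{t\cdot s}a^{s+\rho}\,ds.$$

**Lemma 8.** *For an absolute $C$, the function $e^{-C(1+|t|)}u_t$ is admissible.*

*Proof.* Restrict to $a_1a_2a_3=1$. Shifting contours shows that $f_t$ and each of its logarithmic derivatives are $\ll_Ae^{O_A(|t|)}\|a\|^{-A}$ for every $A$. Any unimodular lattice has $\|a\|^{O(1)}$ flags with Iwasawa coordinate $\asymp a$, because one such flag forces $\operatorname{sys}\gg\min a_i$. Hence $u_t\ll e^{O(|t|)}$, and $u_t$ decays rapidly in the cusp.

Grouping flags by their line gives the required expansion, with
$$w(r,\Lambda)=\frac14\sum_{y\in\Lambda\text{ primitive}}f_t\big(r^{-1/2}|y|^{-1},\,r^{-1/2}|y|,\,r\big)$$
for unimodular planar $\Lambda$. Such a lattice has $O(1+V^2)$ primitive vectors of length at most $V$, which gives the derivative bounds. By unfolding and Mellin inversion, the mean of $w(r,\cdot)$ involves only values of $h^*$ on $s_1-s_2=1$. So this mean is zero.

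For temperedness we use Langlands's spectral decomposition in level one. The spherical spectrum has three parts:

1. cusp forms, and Eisenstein series induced from cusp forms on $\mathrm{GL}_2$;
2. constants, and Eisenstein series induced from characters of a maximal Levi subgroup;
3. unitary minimal Eisenstein series.

Unfold the pairing of each with $u_t$. Forms of the first kind have zero constant term along $N$. For the second kind, each exponent $a^{s+\rho}$ of the constant term has some $s_i-s_j=\pm1$, and the pairing involves only $h^*(-\bar s)=0$. So only the third kind occurs in $u_t$, and it is tempered at every prime. ∎

## 7. Local vectors

Let $\Pi$ be as in Theorem 1, with arithmetic conductor $q^2N_0$. By [LRS, MS], each $\Pi_v$ is induced from tempered representations with real exponents of modulus at most $2/5$.

Let $\psi$ be the standard generic character of $N(\mathbb A)$. The $\psi^{-1}$-Whittaker function of $E(\cdot,s)$ is a product of spherical functions $W_{s,v}$. They are entire in $s$, and $W_{s,p}(1)=1$ for finite $p$.

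Put $\Phi_p^+=1_{\mathbb Z_p^3}$ and $\Phi^+_\infty(x)=e^{-\pi|x|^2}$. For $W_v$ in the $\psi$-Whittaker model of $\Pi_v$ and a Schwartz function $\Phi_v$, define
$$Z_v(s)=\int_{N\backslash G}W_v(g)W_{s,v}(g)\Phi_v(e_3g)|\det g|^{1/2}\,dg,$$
$$J_v(\sigma,W_v)=\int_{N\backslash G}|W_v(g)|^2\Phi_v^+(e_3g)|\det g|^\sigma\,dg.$$
**At $v=q$ we replace $W_{s,q}$ by $q^{1/2}TW_{s,q}$.** At finite places, $K_p$ and $N(\mathbb Z_p)$ have volume one.

The norm $\|W\|^2=\int_{N_2\backslash\mathrm{GL}_2}|W(\operatorname{diag}(b,1))|^2\,db$ is $G$-invariant [Be, Ba]. Hence $J_v(1,W)\asymp\|W\|^2$.

### 7.1. Finite primes other than $q$

Let $W_p$ be the newvector with $W_p(1)=1$.

If $p\nmid N_0$, take $\Phi_p=\Phi_p^+$. The unramified computation gives
$$Z_p(s)=\prod_iL_p(\tfrac12+s_i,\Pi),\qquad J_p(\sigma,W_p)=L_p(\sigma,\Pi\times\tilde\Pi).$$

If $p^c\,\|\,N_0$ with $c\ge1$, take $\Phi_p=1_{e_3+p^c\mathbb Z_p^3}$. By [Ma], the restriction of $W_p$ to $\mathrm{GL}_2$ is given by Shintani's formula in the inverse roots of $L_p(s,\Pi)$, at least one of which is zero. Cauchy's identity gives $\|W_p\|\ll1$ and
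$$Z_p(s)=v_p\prod_iL_p(\tfrac12+s_i,\Pi),\qquad p^{-3c}\le v_p\le1.$$
The vector $W_p$ is fixed by the principal congruence subgroup of level $p^c$. So in Iwasawa coordinates, its support has $|a_i/a_{i+1}|\le p^c$. Thus $|\det g|\le p^{3c}$ in the integral $J_p$, and $J_p(\sigma,W_p)\ll p^{3c}$ for $1\le\sigma\le2$.

### 7.2. The prime $q$

Take $\Phi_q=\Phi_q^+$, and let $W_q$ span the Iwahori-fixed line. Its average over any strictly larger parahoric subgroup vanishes. In particular, $TW_q=0$. Put $V_0=\operatorname{vol}(\mathrm{Iw})/q\asymp q^{-4}$.

**Lemma 9.** *We may normalize $W_q$ so that, for $\Re s_i\ge-1/40$ and $1\le\sigma\le2$,*
$$Z_q(s)=V_0\,q^{2+s_1+s_2+s_3}\big(1+O(q^{-1/4})\big),\qquad J_q(\sigma,W_q)\ll V_0q^{3\sigma}.$$

*Proof.* Let $m\in\mathbb Z^3$ stand for the lattice $\bigoplus q^{-m_a}\mathbb Z_q$, and put $|m|=\sum m_a$. Applying $g^{-1}$ to (1) identifies $N\backslash G/\mathrm{Iw}$ with the set of chains
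$$\mathcal C=(m+e_i,\ m,\ m-e_j),\qquad i\ne j.$$
We use monomial representatives $g$. On this double coset, $|\det g|=q^{-|m|}$ and $\Phi_q(e_3g)=1_{m_3\ge0}$.

For $a<b$, let $d_{ab}$ be the largest difference between the $a$-th and $b$-th coordinates among the three members of $\mathcal C$. The stabilizer of $\mathcal C$ in $N$ is $\{n:\operatorname{ord}_qn_{ab}\ge d_{ab}\}$. So the double coset has measure
$$\operatorname{vol}\mathcal C=\operatorname{vol}(\mathrm{Iw})\,q^{d_{12}+d_{23}+d_{13}}$$
in $N\backslash G$. Also, $W_q$ vanishes outside the sector $d_{12},d_{23}\ge0$.

In this sector $d_{13}\ge d_{12}+d_{23}-1\geq-1$, so $\operatorname{vol}\mathcal C\ge V_0$. Equality holds for the chain $\mathcal C_0$ with $m=(-2,-1,0)$ and $(i,j)=(1,3)$.

Let $\mathcal C,\mathcal C'$ be adjacent chambers in the sector, ordered so that $\operatorname{vol}\mathcal C'=q\operatorname{vol}\mathcal C$. The stabilizer of $\mathcal C$ in $N$ lies in $\ker\psi$. It permutes transitively the other $q$ chambers through their common face. The vanishing of the parahoric average therefore gives $|W_q(\mathcal C)|=q|W_q(\mathcal C')|$.

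The sector is convex, hence connected by such adjacencies. The normalizer of $\mathrm{Iw}$, which relabels chains, acts on $W_q$ by a unitary character. So $|W_q(\mathcal C)|\operatorname{vol}\mathcal C$ is constant on the sector. Normalizing $W_q(\mathcal C_0)=1$, we obtain there
$$|W_q(\mathcal C)|\operatorname{vol}\mathcal C=V_0,\qquad|W_q(\mathcal C)|\le1.$$

All contributing chains have $m_3\ge0$, $m_2\ge-1$ and $m_1\ge-2$. Summing $V_0q^{-\sigma|m|}$ over them gives the bound for $J_q$.

Next, $TW_{s,q}(\mathcal C)$ is an average of $q+1$ terms. Each is a root of unity times $W_{s,q}(m)$ or $W_{s,q}(m+e_i-e_j)$. For a nonzero contribution, the argument must be dominant with last coordinate at least $-1$. So it equals $n-(1,1,1)$ for a partition $n$, and $|m|=|n|-3$. Shintani's formula gives
$$W_{s,q}(n-(1,1,1))=q^{s_1+s_2+s_3}W_{s,q}(n),\qquad|W_{s,q}(n)|\le(3q^{1/40})^{|n|}.$$
Each $n$ arises $O(1)$ times, with weight $q^{3/2-|n|/2}$. So the terms with $n\ne0$ fit in the stated error.

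For $n=0$, we need $j=3$ and $m+e_i-e_3=(-1,-1,-1)$. The choice $i=2$ has $d_{23}=-1$, so only $\mathcal C_0$ contributes. For $\mathcal C_0$, the $q$ intermediate lattices other than $m$ are translates of $(-1,-1,-1)$ by the $(1,3)$ root subgroup, on which $\psi$ is trivial. The contribution is therefore
$$q^{1/2}\,V_0\,\frac q{q+1}\,q^{s_1+s_2+s_3}\,q^{3/2}.\qquad∎$$

### 7.3. The real place

**Lemma 10.** *There are a smooth vector $W_\infty$ and a smooth $\Phi_\infty:\mathbb R^3\to[0,1]$, supported in $|x|\le2$, with the following properties.*

1. *$J_\infty(\sigma,W_\infty)\ll P^{O(1)}$ for $1\le\sigma\le2$.*
2. *For $\Re s$ in a fixed compact subset of $[-1/40,\infty)^3$, the integral $Z_\infty(s)$ converges absolutely and is $\ll P^{O(1)}$.*
3. *$|Z_\infty(0)|\gg P^{-O(1)}$.*

*Proof.* **Choice of vector.** Fix a nonzero, right $\mathrm O(2)$-invariant $\beta\in C_c^\infty(N_2\backslash\mathrm{GL}_2(\mathbb R),\psi)$ that is nonnegative on the torus. By Jacquet [J2, Proposition 5], it is the restriction of a smooth vector $W_\infty$. We have
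$$\|\mathsf DW_\infty\|\ll_{\mathsf D}P^{O_{\mathsf D}(1)}\qquad(\mathsf D\in\mathfrak U(\mathfrak{gl}_3)). \tag{9}$$

We recall the standard argument (compare [J2, N3]). Let $\mathfrak z$ be the centre of $\mathfrak U(\mathfrak{gl}_3)$, and put $\mathfrak n_\psi=\{n-d\psi(n):n\in\mathfrak n\}$. Filter $\mathfrak U/\mathfrak n_\psi\mathfrak U$ by giving $E_{ij}$ degree $i-j+1$. The associated graded space is $\mathbb C[x_{ij}:i\ge j]$.

The generators of $\mathfrak z$ have as symbols the coefficients of the characteristic polynomial of $(x_{ij})$, where $x_{12},x_{23}$ are nonzero constants and $x_{13}=0$. These can be solved successively for $x_{33},x_{32},x_{31}$. Hence
$$\mathfrak U(\mathfrak{gl}_3)=\mathfrak n_\psi\mathfrak U(\mathfrak{gl}_3)+\mathfrak U(\mathfrak{gl}_2)\mathfrak z.$$
Apply this to $\operatorname{Ad}(b)\mathsf D$ for $b\in\mathrm{GL}_2(\mathbb R)$. It shows that the restriction of $\mathsf DW_\infty$ is obtained from $\beta$ by a differential operator depending polynomially on the infinitesimal character. This proves (9).

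**Weighted norms.** We claim that, for every smooth $W$,
$$J_\infty(\sigma,W)\ll P^{O(1)}\sum_{\deg\mathsf D\le2}\|\mathsf DW\|^2\qquad(9/10\le\sigma\le2), \tag{10}$$
where $\mathsf D$ runs over monomials in a fixed basis. It suffices to treat the two endpoints.

For $\sigma=2$, put $y_i=a_i/a_{i+1}$. Then $\det a=y_1y_2^2a_3^3\le(1+y_1^2)(1+y_2^2)a_3^3$. Multiplication of $W(ak)$ by $y_i$ is, up to a constant, the action of $\operatorname{Ad}(k^{-1})E_{i,i+1}$. The invariance of the norm gives (10).

For $\sigma=9/10$, write $L_\infty(s,\Pi\times\tilde\Pi)=\prod_{j=1}^9\Gamma_{\mathbb R}(s+\kappa_j)$. Here $\Re\kappa_j\ge-4/5$ and $\kappa_j\ll P^{O(1)}$. By [J1], the function $J_\infty(s,W)$ is an entire multiple of this factor and is bounded at infinity in vertical strips. It also satisfies
$$\frac{|J_\infty(s,W)|}{\prod_j|\Gamma_{\mathbb R}(s+\kappa_j)|}=\frac{|J_\infty(1-s,\tilde W)|}{\prod_j|\Gamma_{\mathbb R}(1-s+\bar\kappa_j)|},$$
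where the dual Whittaker function $\tilde W$ has the same norm as $W$.

Thus $J_\infty(s,W)\prod_j(s+\kappa_j)$ is holomorphic for $\Re s\ge0$. On $\Re s=1$ it is $\ll(P(1+|s|))^{O(1)}\|W\|^2$. The functional equation and Stirling's formula give the same bound on $\Re s=0$. Phragmén–Lindelöf now gives (10) at $9/10$. The integral itself converges there by Landau's lemma, since its integrand is nonnegative.

Together with (9), this proves property 1.

**Upper bound.** The Vinogradov–Takhtajan integral formula shows that $W_{\Re s,\infty}>0$ and $|W_{s,\infty}|\le W_{\Re s,\infty}$ on the torus. For real $\sigma$, Stade's formula [St] reads
$$J_\infty(r,W_{\sigma,\infty})=c\prod_{i,j}\Gamma_{\mathbb R}(r+\sigma_i+\sigma_j).$$
By Landau's lemma, this integral converges for $r>-2\min\sigma_i$. Cauchy–Schwarz, (9) and (10) give
$$\int|\mathsf DW_\infty|\,|W_{s,\infty}|\,\Phi_\infty^+|\det|^{1/2}\le J_\infty(\tfrac9{10},\mathsf DW_\infty)^{1/2}J_\infty(\tfrac1{10},W_{\Re s,\infty})^{1/2}\ll_{\mathsf D}P^{O_{\mathsf D}(1)}. \tag{11}$$
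Since $\Phi_\infty\ll\Phi_\infty^+$, property 2 follows.

**Lower bound.** Let $\omega$ be the central character of $\Pi_\infty$. Then
$$Z_\infty(0)=\int_0^\infty\!\!\int_{\mathrm{SO}(3)}\Phi_\infty(ye_3k)\,\omega(y)\,y^{3/2}\,\lambda(k)\,dk\,d^\times y,$$
where
$$\lambda(k)=\int_{N_2\backslash\mathrm{GL}_2}W_\infty(bk)W_{0,\infty}(b)|\det b|^{-1/2}\,db.$$
The function $\lambda$ depends only on $e_3k$, and $\lambda(1)$ is a positive absolute constant. By (11) and Sobolev's inequality on $\mathrm{SO}(3)$, it has Lipschitz constant $\ll P^{O(1)}$. The same holds for $\omega$ near $1$. Take $\Phi_\infty$ to be a bump of radius $(2P)^{-C}$ around $e_3$, with $C$ large. This gives property 3. ∎

## 8. Proof of Theorem 1

By Li [Li], we have $L(1+\varepsilon,\Pi\times\tilde\Pi)\ll_\varepsilon C(\Pi)^\varepsilon$. In particular, the convexity bound holds for $L(s,\Pi)$. We may therefore assume that $q$ is large and $N_0\le P<q$.

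Let $\varphi\in\Pi$ have Whittaker function $\prod W_v$. Then $T\varphi=0$. Put $\Phi=\prod\Phi_v$ and $\theta(g)=\sum_{x\in\mathbb Q^3\setminus0}\Phi(xg)$. Define $\theta^+$ in the same way from $\prod\Phi_v^+$.

**The norm.** By Minkowski's theorem, $\alpha\ll\theta^+$ on $1\le|\det g|\le2$. Rankin–Selberg unfolding and §7 give
$$\int_X|\varphi|^2\alpha\ll\int_{G(\mathbb Q)\backslash G(\mathbb A)}|\varphi|^2\theta^+|\det|^{1+\varepsilon}\asymp\prod_vJ_v(1+\varepsilon,W_v)\ll q^{-1+O(\varepsilon)}P^{O(1)}. \tag{12}$$

**The period.** Suppose that $\Re(s_1-s_2)$, $\Re(s_2-s_3)$ and $\Re s_3$ are large. Unfolding gives
$$Z(s):=\int_{G(\mathbb Q)\backslash G(\mathbb A)}\varphi\cdot q^{1/2}TE(\cdot,s)\cdot\theta\,|\det|^{1/2}=c\,Z_\infty(s)Z_q(s)\prod_{p\mid N_0}v_p\prod_{i=1}^3L^{(q)}(\tfrac12+s_i,\Pi).$$
Here $c>0$ is absolute, and $L^{(q)}$ omits the Euler factor at $q$. The right side continues holomorphically to $\Re s_i>-1/40$, with polynomial growth in vertical strips.

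Lemmas 9 and 10 give
$$|Z(0)|\gg q^{-2}P^{-O(1)}|L(\tfrac12,\Pi)|^3. \tag{13}$$
Combined with the convexity bound, they also give
$$Z(s)\ll q^{-1/2+\varepsilon}\big(P(1+|s|)\big)^{O(1)}\qquad(|\Re s_i|\le1/50). \tag{14}$$

**Two bounds for a Fourier transform.** Put
$$I(t)=\int_{\Re s=0}h(s)e^{t\cdot s}Z(s)\,ds.$$
Shifting contours within the range of (14) gives
$$I(t)\ll q^{-1/2+\varepsilon}P^{O(1)}e^{-|t|/50}. \tag{15}$$

Alternatively, shift into the region of absolute convergence and apply (8). Write $g=y^{1/3}g_1$ with $y>0$ and $|\det g_1|=1$. Then
$$I(t)\ll\int_0^\infty e^{-(t_1+t_2+t_3+\log y)^2/12}\,y^{1/2}\,\Big|\int_X\varphi\cdot q^{1/2}Tu_t\cdot\theta(y^{1/3}\,\cdot)\Big|\,d^\times y.$$
The function $\theta(y^{1/3}\,\cdot)$ is $K_p$-invariant for all $p\nmid N_0$. It is bounded by the number of lattice vectors of length at most $2y^{-1/3}$, which is $\ll(1+y^{-1})\alpha$. So Lemma 8, Proposition 7 and (12) give
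$$I(t)\ll q^{-1/2-\delta_1+\varepsilon}P^{O(1)}e^{C|t|} \tag{16}$$
for an absolute $C$.

**Conclusion.** Let $\Delta(s)=\prod_{i<j}(s_i-s_j)$. Near $0$ we have $h(s)Z(s)=\Delta(s)Z(0)+O(|s|^4)$. Also, $\Delta(\partial)\Delta$ is a nonzero constant. Fourier inversion therefore gives
$$|Z(0)|\ll\int_{\mathbb R^3}|t|^3|I(t)|\,dt.$$
Use (16) for $|t|\le(\delta_1/2C)\log q$, and (15) elsewhere. For small enough $\varepsilon$, this gives $Z(0)\ll q^{-1/2-3\delta}P^{O(1)}$ with an absolute $\delta>0$. By (13),
$$|L(\tfrac12,\Pi)|^3\ll q^{3/2-3\delta}P^{O(1)}.\qquad∎$$

## 9. The applications

**Proof of Theorem 2.** If $\chi$ is ramified at $q$, then $C(\chi)\ge q$, and the convexity bound suffices.

Otherwise put $\Pi=\operatorname{ad}\pi\otimes\chi$. Since $\pi_q$ is a twist of Steinberg, $\pi$ is not dihedral. By [GJ], $\Pi$ is cuspidal and $\Pi_q$ is an unramified twist of Steinberg. Moreover, $C(\Pi)\ll q^2(P_\pi C(\chi))^{O(1)}$. Theorem 1 gives the first bound.

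Multiplying by $L(\frac12,\chi)\ll C(\chi)$ gives Hypothesis $H(\mathcal F)$ of [N1] for every family $\mathcal F$ over $\mathbb Q$.

For the second bound, we may twist $\pi$ so that $\pi_q$ has conductor $q$ and the central character has finite order. By convexity, we may also assume $P_\pi\le q$. These pairs $(q,\pi)$ form a single family, with finitely many members for each $q$. Apply [N1, Theorem 2] to this family, and use $C(\operatorname{ad}\pi\times\tau)\ll q^4(P_\pi C(\tau))^{O(1)}$. ∎

**Proof of Corollary 3.** Let $g$ be an $L^2$-normalized Hecke–Maass cusp form of level one, with spectral parameter $t_g$. Ichino's formula [I], the local computation at $q$ in [N2, §4], and the lower bound for adjoint $L$-values at $1$ in [HL] give
$$|\mu_f(g)|^2\ll q^{-1+\varepsilon}(1+|t_g|)^{O(1)}|L(\tfrac12,\operatorname{ad}f\times g)|.$$
For the level-one Eisenstein series $E_{1/2+it}$, Rankin–Selberg unfolding similarly gives
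$$|\mu_f(E_{1/2+it})|\ll q^{-1/2+\varepsilon}(1+|t|)^{O(1)}|L(\tfrac12+it,\operatorname{ad}f)|.$$
Every local component of $g$ is a principal series. So Theorem 2 saves a power of $q$ in both estimates, with polynomial dependence on the spectral parameter. The spectral coefficients of $\Psi$ decay faster than any power, and summing its spectral expansion completes the proof. ∎
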